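\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{THEOREM}
\newtheorem{lemma}[thm]{LEMMA}
\theoremstyle{remark}
\newtheorem{remarks}[thm]{REMARKS}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\fp}{\mathfrak p}
\newcommand{\sD}{\mathsf D}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\p}{\partial}
\newcommand{\ph}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Quantum diffusion in a high Landau level]{Quantum diffusion and the Ando--Uemura conductivity in a high Landau level with white-noise disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
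We study a charged quantum particle in the plane, restricted to the $n$th Landau level of a constant magnetic field and scattered by a white-noise potential. The potential may be Gaussian, a Poisson ensemble of point impurities of bounded strength, or a sum of both. For Gaussian noise Ando and Uemura predicted in 1974 that the level is broadened into a semi-ellipse and that the longitudinal conductivity has the peak value $(n+\frac12)e^2/(\pi^2\hbar)$, whatever the strength of the disorder. We prove that their theory, and its extension to multiple scattering by point impurities, becomes exact as $n\to\infty$. The energy resolution, measured in units of the level width, may shrink like a small power of $n$. We also prove that the particle diffuses, with explicit diffusion coefficients, over a number of collision times which grows like a small power of $n$. For Gaussian noise it follows that, even in the infinite-time average, the particle spreads over distances exceeding the cyclotron radius by a power of $n$. All results hold in the infinite plane.
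\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Landau level has no kinetic-energy dispersion. Its width and its ability to carry a dissipative current are both produced by disorder, so that the strength of the disorder cannot serve as an expansion parameter. The standard description of this situation is the self-consistent Born approximation of Ando and Uemura \cite{AU}. For short-range disorder it gives the $n$th level a semi-elliptic density of states, of half-width $\Gamma_0$ say, and the longitudinal conductivity
\begin{equation}\label{AUlaw}
\sigma_{xx}(E)=\frac{e^2}{\pi^2\hbar}\Big(n+\frac12\Big)\Big(1-\frac{E^2}{\Gamma_0^2}\Big)\,,\qquad |E|\le\Gamma_0\,.
\end{equation}
Ando \cite{A} extended the theory to repeated scattering by single impurities. For a fixed level these are uncontrolled approximations. Indeed, the exact density of states of the lowest level, found by Wegner \cite{W} for Gaussian white noise and by Br\'ezin, Gross, and Itzykson \cite{BGI} for general white noise, differs from the self-consistent one.

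The theory is expected to become exact as $n\to\infty$. The evidence is due to Benedict and Chalker \cite{BC} and to Carra, Chalker, and Benedict \cite{CCB}, who found that diagrams with crossing lines are suppressed in this limit. Such an order-by-order argument accounts for each fixed moment of the density of states. It does not control transport, for which the number of collisions has to grow with $n$. The rigorous literature contains upper bounds on the density of states of every level, by Hupfer, Leschke, and Warzel \cite{HLW}, and the existence of an energy with non-trivial transport in each Landau band of an alloy-type model, by Germinet, Klein, and Schenker \cite{GKS}. We know of no proof of \eqref{AUlaw}, or of diffusive motion in a disordered Landau level.

Without a magnetic field, quantum diffusion beyond the collision time was proved by Erd\H{o}s, Salmhofer, and Yau \cite{ESY} and by Black, Drogin, and Hern\'andez \cite{BDH} for weak random potentials. For random band matrices it is due to Erd\H{o}s and Knowles \cite{EK}, and much longer times have since been reached for that model in two dimensions \cite{DYYY}. None of these results applies to a Landau level, which has neither a free evolution to expand around nor independent matrix elements.

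The present paper proves the predictions of the self-consistent theory for every white noise with bounded jumps. The proof has two steps. The first step determines the averages of one and of two resolvents. It uses integration by parts and the Poincar\'e inequality, a familiar combination for random matrices \cite{PS}, which was applied to diffusion in \cite{BDH}. The necessary smallness comes from the fact that the states attached to two points of the plane are nearly orthogonal in a high level, unless the points almost coincide. We first show that the self-energy \emph{operator} is nearly constant, and only then deduce that the local Green function is nearly constant. This order is what allows us to treat impurities of fixed strength. For Gaussian matrices a related mechanism underlies the intrinsic freeness of Bandeira, Boedihardjo, and van Handel \cite{BBH}. The second step passes from resolvents to transport by means of a fourth-moment bound and a Tauberian argument.

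The main results are Theorem \ref{thm:cond} on the conductivity and Theorem \ref{thm:diff} on diffusion. They cover times $t=o(n^{1/72})$, in units of the collision time, and the corresponding energy resolutions. Theorem \ref{thm:loc} draws a consequence for infinite times.

\section{The model and basic asymptotic results for resolvents}\label{sec:model}

We choose units in which $\hbar$, the charge, and the magnetic field equal $1$. Let $n\ge1$, and let $\cH\subset \mathrm L^2(\R^2)$ be the eigenspace of the $n$th Landau level in the symmetric gauge. The cyclotron radius is $R:=\sqrt{2n+1}$. In terms of the Laguerre polynomial $L_n$, the projection $P$ onto $\cH$ has the kernel
\[
P(x,x')=\frac1{2\pi}\,f(x-x')\,\e^{\ii(x_1x_2'-x_2x_1')/2}\,,\qquad f(x):=L_n(|x|^2/2)\,\e^{-|x|^2/4}\,.
\]
We put $\mu(\dd x):=\dd x/2\pi$, $\ph_x:=\sqrt{2\pi}\,P(\cdot,x)$, and $\Pi_x:=|\ph_x\ra\la\ph_x|$. Scalar products are linear in the second entry. Then
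\begin{equation}\label{frame}
\|\ph_x\|=1\,,\qquad |\la\ph_x|\ph_{x'}\ra|=|f(x-x')|\,,\qquad \int\mu(\dd x)\,\Pi_x=1\quad\text{on }\cH\,.
\end{equation}
The components of the guiding centre $X=(X_1,X_2)$ form a canonical pair which acts irreducibly on $\cH$. We write $\cS\subset\cH$ for its Schwartz space, which contains all $\ph_x$. The unitary $W_q:=\e^{\ii q\cdot X}$, $q\in\R^2$, is a magnetic translation $U_a$ by a vector $a$ with $|a|=|q|$. We use the standard relations
\begin{gather}
U_a\Pi_xU_a^*=\Pi_{x+a}\,,\qquad U_aW_qU_a^*=\e^{-\ii q\cdot a}\,W_q\,,\label{cov}\\
\int\mu(\dd x)\,\e^{\ii q\cdot x}\,\Pi_x=f(q)W_q\,,\qquad \la\ph_0|W_q\ph_0\ra=f(q)\,.\label{form}
\end{gather}

The disorder is specified by a compactly supported probability measure $\kappa$ on $\R$, which does not depend on $n$. Let $\xi$ be the centred white noise on $\R^2$ with
\[
\E\,\e^{\ii\xi(h)}=\exp\int\mu(\dd x)\int\kappa(\dd v)\,\frac{\e^{\ii vh(x)}-1-\ii vh(x)}{v^2}
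\]
for real test functions $h$. The choice $\kappa=\delta_0$ gives Gaussian noise. The choice $\kappa=\delta_v$ with $v\ne0$ gives Poisson impurities of strength $v$, on average $v^{-2}$ of them per flux quantum, with the mean potential subtracted. The restriction of the potential $2\pi\xi$ to $\cH$ is the random Hamiltonian
\begin{equation}\label{H}
H:=\int\xi(\dd x)\,\Pi_x\,.
\end{equation}
It is almost surely essentially self-adjoint on $\cS$, see Lemma \ref{lem:sa}. The condition $\kappa(\R)=1$ only fixes the unit of energy. Throughout we write
\[
G:=(H-z)^{-1}\,,\qquad z=E+\ii\eta\,,\qquad E\in\R\,,\quad 0<\eta\le1\,.
\]
Constants $C$, and those implied by $\mathcal O$, depend only on $\kappa$.

We need the usual algebra of covariant observables \cite{BES}. Let $\cN$ consist of the essentially bounded random operators $A$ on $\cH$ which turn into $U_aAU_a^*$ when the noise is shifted by $a$. By irreducibility $\E A$ is a multiple $\tau(A)$ of the identity. Moreover,
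\[
\tau(A^*A)=\int\mu(\dd x)\,\E|\la\ph_x|A\ph_0\ra|^2=\int\mu(\dd x)\,\E|\la\ph_0|A\ph_{-x}\ra|^2=\tau(AA^*)\,.
\]
Thus $\tau$ is a faithful normal tracial state, and $\tau/2\pi$ is the trace per unit area. The norms $\|A\|_p:=\tau(|A|^p)^{1/p}$ obey H\"older's inequality \cite{N}. The automorphisms $\alpha_q(A):=W_qAW_q^*$ preserve $\tau$. The normalized density of states $\rho_n$ is the distribution of $H$ in the state $\tau$.

For $A\in\cN$ the function $q\mapsto\tau(\alpha_{-q}(A^*)A)$ is continuous and positive definite. It is therefore the Fourier transform of a finite measure $\fp[A]$ on $\R^2$. Taking Fourier transforms and using \eqref{form} gives
\begin{equation}\label{conv}
\E\,|A\psi|^2=|\psi|^2*\fp[A]\qquad\text{for all }\psi\in\cH\,.
\end{equation}
So $\fp[A]$ is the distribution of the displacement caused by $A$. If $A$ is a function of $H$, then $\fp[A]$ is even, because the model is invariant under $x\mapsto-x$. By this symmetry and the trace property,
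\begin{equation}\label{K}
K_q(z):=\int\fp[G](\dd x)\,\e^{\ii q\cdot x}=\tau(W_q^*GW_qG^*)\,.
\end{equation}

It remains to introduce the limiting objects. For $\im z>0$ the equation
\begin{equation}\label{sce}
\omega=z+\int\frac{\kappa(\dd v)}{v-\omega}
\end{equation}
has exactly one solution $\omega=\omega(z)$ with $\im\omega>0$. The function $r(z):=\omega(z)-z$ is the Stieltjes transform of the free convolution of $\kappa$ with the standard semicircle law. It satisfies $|r|\le1$ and extends continuously to the closed upper half-plane. For these facts see Biane \cite{Bi}. The extension is uniformly continuous, since it vanishes at infinity. We put
\[
m(z):=-\frac1{\omega(z)}=\int\frac{\rho(\dd E')}{E'-z}\,,\qquad \sD(E):=\im r(E+\ii0)\,.
\]
The first formula defines a probability measure $\rho$. Physically, $-r$ is the self-energy of the self-consistent theory.

\begin{thm}[\textbf{For one resolvent}]\label{thm:one}
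For all $n\ge1$, $E\in\R$, and $0<\eta\le1$ we have
\[
\big(\E\,|\la\ph_0|G\ph_0\ra-m(z)|^2\big)^{1/2}\le Cn^{-1/4}\eta^{-10}\,.
\]
In particular, $|\tau(G)-m(z)|$ obeys the same bound, and $\rho_n\to\rho$ weakly as $n\to\infty$.
\end{thm}

\begin{thm}[\textbf{For two resolvents}]\label{thm:two}
Under the same assumptions, and for all $q\in\R^2$,
\[
\bigg|K_q(z)-\frac{\im m(z)}{\eta+(1-f(q)^2)\im r(z)}\bigg|\le Cn^{-1/4}\eta^{-15}\,.
\]
\end{thm}

The measure $\rho$ is the freely infinitely divisible law which corresponds to the noise under the Bercovici--Pata bijection \cite{BP}. That isotropic random rank-one jumps produce these laws was shown for matrices in \cite{BG,CD}.

\section{Underlying estimates for the self-energy}

The size of $n$ enters the proofs of Theorems \ref{thm:one} and \ref{thm:two} only through the following lemma. We abbreviate $\varepsilon:=n^{-1/4}$ and write $\|\cdot\|_{\rm HS}$ for the ordinary Hilbert--Schmidt norm.

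\begin{lemma}\label{lem:overlap}
For all $x\in\R^2$ and $\psi\in\cH$,
\begin{equation}\label{small}
\int\mu(\dd w)\,f(w-x)^2\,|\la\ph_w|\psi\ra|^2\le C\varepsilon^2\|\psi\|^2\,.
\end{equation}
If $|c_w|\le|\la\ph_w|\psi\ra|\,|\la\ph_w|\psi'\ra|$ for all $w\in\R^2$, then
\begin{equation}\label{HS}
\Big\|\int\mu(\dd w)\,c_w\Pi_w\Big\|_{\rm HS}\le C\varepsilon\,\|\psi\|\,\|\psi'\|\,.
\end{equation}
\end{lemma}

\begin{proof}
The classical bounds on Laguerre functions \cite[Lemma 1.5.3]{T} imply
\[
f(w)^2\le C\big(n^{-1/2}|w|^{-1}+n^{-2/3}\big)\,.
\]
For $|w-x|\le1$ we use $|\la\ph_w|\psi\ra|\le\|\psi\|$ and integrate this bound. For $|w-x|>1$ we use $f^2\le Cn^{-1/2}$ and \eqref{frame}. This proves \eqref{small}. The square of the left-hand side of \eqref{HS} equals
\[
\iint\mu(\dd w)\mu(\dd w')\,\overline{c_w}\,c_{w'}\,f(w-w')^2\,.
\]
By the Cauchy--Schwarz inequality and \eqref{small}, the integral over $w'$ is at most $C\varepsilon^2\|\psi\|\|\psi'\|$ in modulus. Finally, $\int\mu(\dd w)|c_w|\le\|\psi\|\|\psi'\|$ by \eqref{frame}.
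\end{proof}

Next we recall the Malliavin calculus of the noise \cite{NV,SUV}. Write $y=(w,v)\in\R^2\times\operatorname{supp}\kappa$ and $\lambda:=\mu\otimes\kappa$. The chaos expansion identifies the square-integrable functionals of $\xi$ with the Fock space over $\mathrm L^2(\lambda)$. The annihilation operator $\p=(\p_y)$ and its adjoint $\delta$ are closed, and $\E\,\delta(u)=0$. They satisfy
\begin{gather}
\E|Z-\E Z|^2\le\E\int\lambda(\dd y)\,|\p_yZ|^2\,,\label{poincare}\\
\E|\delta(u)|^2\le\E\int\lambda(\dd y)\,|u_y|^2+\E\iint\lambda(\dd y)\lambda(\dd y')\,|\p_{y'}u_y|^2\,.\label{skorokhod}
\end{gather}
For an expression $Z$ in $H$, let $Z^y$ be the same expression with $H$ replaced by $H+v\Pi_w$. On the variables used below $\p_y$ acts as the difference quotient
\[
\p_yZ=(Z^y-Z)/v\,,
\]
read as a derivative if $v=0$. We use this formula as the definition of $\p_yZ$ for every $y$, also for operators. The product rule is $\p_y(ZZ')=Z^y\,\p_yZ'+(\p_yZ)Z'$. For $Y:=GW_qG^*$ the resolvent identity gives
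\begin{equation}\label{der}
\p_yG=-G^y\Pi_wG\,,\qquad \p_yY=-G^y\Pi_wY-Y^y\Pi_wG^*\,.
\end{equation}
Hence, by \eqref{frame},
\begin{equation}\label{derbound}
\int\lambda(\dd y)\,\|(\p_yG)\psi\|^2\le\eta^{-4}\|\psi\|^2\,,\qquad
\int\lambda(\dd y)\,\|(\p_yY)\psi\|^2\le4\eta^{-6}\|\psi\|^2\,.
\end{equation}
These formulas remain valid if a bounded self-adjoint operator is added to $H$. The next lemma is proved in the appendix.

\begin{lemma}\label{lem:ibp}
Let $Z$ be $G$ or $Y$, possibly with a fixed bounded self-adjoint operator added to $H$. For $\psi,\psi'\in\cH$ the variable $\la\psi|Z\psi'\ra$ lies in the domain of $\p$, with derivative $\la\psi|(\p_yZ)\psi'\ra$. If $\psi\in\cS$, then
\begin{equation}\label{ibp}
\la H\psi|Z\psi'\ra=\delta(u)+\int\lambda(\dd y)\,\la\psi|\Pi_w(\p_yZ)\psi'\ra\,,\qquad u_y:=\la\psi|\Pi_wZ^y\psi'\ra\,.
\end{equation}
\end{lemma}

We now introduce
\[
g_w:=\la\ph_w|G\ph_w\ra\,,\qquad \hat g_y:=\la\ph_w|G^y\ph_w\ra\,,\qquad \theta_y:=(1+vg_w)^{-1}\,.
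\]
The formula for rank-one perturbations yields
\begin{equation}\label{theta}
\Pi_wG^y=\theta_y\Pi_wG\,,\qquad \hat g_y=\theta_yg_w\,,\qquad \theta_y=1-v\hat g_y\,,\qquad |\theta_y|\le C\eta^{-1}\,.
\end{equation}
The last bound also holds for $(\theta_y)^{y'}$. The trace terms in \eqref{ibp} involve the two fields
\[
\gamma_w:=\int\kappa(\dd v)\,\hat g_y\,,\qquad
\beta_w:=\e^{-\ii q\cdot w}\int\kappa(\dd v)\,\la\ph_w|Y^y\ph_w\ra
=\e^{-\ii q\cdot w}\la\ph_w|Y\ph_w\ra\int\kappa(\dd v)\,|\theta_y|^2\,.
\]
Both are bounded, and they are stationary by \eqref{cov}. Consequently the operators
\[
\Gamma:=\int\mu(\dd w)\,\gamma_w\Pi_w\,,\qquad B:=W_q^*\int\mu(\dd w)\,\e^{\ii q\cdot w}\beta_w\Pi_w
\]
belong to $\cN$. By \eqref{form} we have $\tau(\Gamma)=\E\gamma_0$ and $\tau(B)=f(q)\,\E\beta_0$.

\begin{lemma}\label{lem:conc}
We have $\|\Gamma-\tau(\Gamma)\|_2\le C\varepsilon\eta^{-4}$ and $\|B-\tau(B)\|_2\le C\varepsilon\eta^{-7}$.
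\end{lemma}

\begin{proof}
Let $T$ be $\Gamma$ or $B$. A matrix element of $T$ is an integral of $\gamma_w$ or $\beta_w$ against an integrable function. By Lemma \ref{lem:ibp} and \eqref{derbound} we may apply $\p$ under the integral sign. We use \eqref{poincare} for the components of $T\ph_0$ in an orthonormal basis, and then covariance and \eqref{frame}:
\begin{align*}
\|T-\tau(T)\|_2^2&\le\int\lambda(\dd y')\,\E\|(\p_{y'}T)\ph_0\|^2
=\int\lambda(\dd y')\,\E\|(\p_{(0,v')}T)\ph_{-w'}\|^2\\
&=\int\kappa(\dd v')\,\E\|\p_{(0,v')}T\|_{\rm HS}^2\,.
\end{align*}
It suffices to bound $\|\p_{y'}T\|_{\rm HS}$ for each fixed $y'$ and each realization of the noise. From \eqref{der} and \eqref{theta} we get
\[
|\p_{y'}g_w|=|\la\ph_w|G^{y'}\ph_{w'}\ra|\,|\la\ph_w|G^*\ph_{w'}\ra|\,,\qquad
\p_{y'}\hat g_y=\theta_y\,(\theta_y)^{y'}\,\p_{y'}g_w\,.
\]
The vectors $G^{y'}\ph_{w'}$ and $G^*\ph_{w'}$ do not depend on $w$ and have norm at most $\eta^{-1}$. Since $|\p_{y'}\gamma_w|\le C\eta^{-2}|\p_{y'}g_w|$, the bound \eqref{HS} gives $\|\p_{y'}\Gamma\|_{\rm HS}\le C\varepsilon\eta^{-4}$.

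Next, $\p_{y'}\theta_y=-v\,\p_{y'}\hat g_y$ and $\|Y\|\le\eta^{-2}$. The product rule therefore gives
\[
|\p_{y'}\beta_w|\le C\eta^{-2}\,|\la\ph_w|(\p_{y'}Y)\ph_w\ra|+C\eta^{-5}\,|\p_{y'}g_w|\,.
\]
By \eqref{der}, $\p_{y'}Y$ is a sum of two rank-one operators of norm at most $\eta^{-3}$. We may thus split $\p_{y'}\beta_w$ into three terms, to each of which \eqref{HS} applies. The result is $\|\p_{y'}B\|_{\rm HS}\le C\varepsilon\eta^{-7}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one}]
We prove the stronger statement
\begin{equation}\label{local}
\bigg(\E\Big|\hat g_{(0,v)}-\frac1{v-\omega(z)}\Big|^2\bigg)^{1/2}\le C\varepsilon\eta^{-10}\,,\qquad v\in\{0\}\cup\operatorname{supp}\kappa\,.
\end{equation}
The theorem is the case $v=0$. Formula \eqref{ibp} with $Z=G$ and $\psi=\psi'=\ph_0$ reads
\begin{equation}\label{SD1}
1+zg_0+\la\ph_0|\Gamma G\ph_0\ra=\delta(u)\,,\qquad u_y=\la\ph_0|\ph_w\ra\,\theta_y\,\la\ph_w|G\ph_0\ra\,.
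\end{equation}
By \eqref{small} we have $\int\lambda(\dd y)|u_y|^2\le C\varepsilon^2\eta^{-4}$. Moreover,
\[
|\p_{y'}u_y|\le C|f(w)|\Big(\eta^{-1}|\la\ph_w|(\p_{y'}G)\ph_0\ra|+|\p_{y'}\hat g_y|\,|\la\ph_w|G\ph_0\ra|\Big)\,.
\]
We integrate the square of the first term over $y$ by \eqref{small} and then over $y'$ by \eqref{derbound}. For the second term we integrate over $y'$ first, using \eqref{derbound} for $G^y$, and then over $y$ by \eqref{small}. Each contributes at most $C\varepsilon^2\eta^{-6}$. So \eqref{skorokhod} gives $\E|\delta(u)|^2\le C\varepsilon^2\eta^{-6}$.

Put $\omega_*:=z+\tau(\Gamma)$, and note that $\im\omega_*\ge\eta$. By the trace property, $\E\|(\Gamma-\tau(\Gamma))^*\ph_0\|^2=\|\Gamma-\tau(\Gamma)\|_2^2$. Hence \eqref{SD1} and Lemma \ref{lem:conc} imply
\[
\big(\E|1+\omega_*g_0|^2\big)^{1/2}\le C\varepsilon\eta^{-5}\,.
\]
It follows that the variable
\begin{equation}\label{diffg}
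\hat g_{(0,v)}-\frac1{v-\omega_*}=-\theta_{(0,v)}\,\frac{1+\omega_*g_0}{v-\omega_*}
\end{equation}
has root mean square at most $C\varepsilon\eta^{-7}$. Averaging over the noise and over $v$ gives
\[
\omega_*=z+d+\int\frac{\kappa(\dd v)}{v-\omega_*}\,,\qquad |d|\le C\varepsilon\eta^{-7}\,.
\]
If $|d|>\eta/2$, then $\varepsilon\eta^{-8}\ge1/C$, and \eqref{local} holds because its left-hand side is at most $2/\eta$. Otherwise we absorb the error into the spectral parameter, as in \cite{HT}. Uniqueness for \eqref{sce} gives $\omega_*=\omega(z+d)$. Since $|r|\le1$, Cauchy's estimate yields
\[
|\omega_*-\omega(z)|\le(1+2/\eta)|d|\le C\varepsilon\eta^{-8}\,.
\]
Replacing $\omega_*$ by $\omega(z)$ on the left-hand side of \eqref{diffg} thus costs at most $C\varepsilon\eta^{-10}$. This proves \eqref{local}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Write $K=K_q(z)$ and $f=f(q)$. We use \eqref{ibp} with $Z=Y$, $\psi=W_q\ph_0$, and $\psi'=\ph_0$, and take expectations. Since $HY=W_qG^*+zY$, formula \eqref{der} leads to the exact identity
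\begin{equation}\label{SD2}
\tau(G^*)+zK+\tau\big(\alpha_{-q}(\Gamma)\,W_q^*Y\big)+\tau(BG^*)=0\,.
\end{equation}
Lemma \ref{lem:conc} and \eqref{local} give $\|\Gamma-r\|_2\le C\varepsilon\eta^{-10}$. To evaluate $B$ we put
\[
\Theta:=\int\kappa(\dd v)\,\Big|1-\frac v{v-\omega}\Big|^2=|\omega|^2\,\frac{\im r}{\im\omega}\le C\eta^{-2}\,,
\]
where the second equality uses the imaginary part of \eqref{sce}. By \eqref{theta} and \eqref{local},
\[
\E\Big|\int\kappa(\dd v)\,|\theta_{(0,v)}|^2-\Theta\Big|\le C\varepsilon\eta^{-11}\,.
\]
By \eqref{K} we have $\E Y=KW_q$, so that $\E\la\ph_0|Y\ph_0\ra=fK$. Therefore $\E\beta_0=\Theta fK+\mathcal O(\varepsilon\eta^{-13})$, and Lemma \ref{lem:conc} gives
\[
\|B-\Theta f^2K\|_2\le C\varepsilon\eta^{-13}\,.
\]
We insert these approximations and Theorem \ref{thm:one} into \eqref{SD2}. With $|K|\le\|Y\|\le\eta^{-2}$ we obtain
\[
\overline m+\omega K+\overline m\,\Theta f^2K=\mathcal O(\varepsilon\eta^{-14})\,.
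\]
Since $m=-1/\omega$ and $\im\omega=\eta+\im r$, this is the same as
\[
\frac{\omega}{\im\omega}\,\big(\eta+(1-f^2)\im r\big)\,K=\frac1{\overline\omega}+\mathcal O(\varepsilon\eta^{-14})\,.
\]
The factor in front of $K$ has modulus at least $\eta$, and $\im\omega/|\omega|^2=\im m$. The claim follows.
\end{proof}

\section{From resolvents to conductivity and diffusion}

\subsection{Definitions and results}

The \emph{longitudinal conductivity} at Fermi energy $E$ and energy resolution $\eta$, in units of $e^2/\hbar$, is
\begin{equation}\label{kubo}
\sigma_n(E,\eta):=\frac{\eta^2}{2\pi^2}\int\fp[G](\dd x)\,x_1^2=\frac{\eta^2}{2\pi^2}\,\big\|[X_1,G]\big\|_2^2\,.
\end{equation}
This is the Kubo--Greenwood formula. Indeed, with the velocity $\dot X_1=\ii[H,X_1]$ and the Lorentzian $\Delta=(\eta/\pi)G^*G$, it is $\pi$ times the trace per unit area of $\dot X_1\Delta\dot X_1\Delta$.

\begin{thm}[\textbf{Asymptotics of the conductivity}]\label{thm:cond}
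For all $n\ge1$, $E\in\R$, and $0<\eta\le1$,
\[
\sigma_n(E,\eta)=\frac{n+\frac12}{\pi^2}\,\Big[\im m(E+\ii\eta)\,\im r(E+\ii\eta)+\mathcal O\big(n^{-1/8}\eta^{-9}\big)\Big]\,.
\]
\end{thm}

For the time evolution we consider the probability measures
\[
\fp_t:=\fp[\e^{-\ii tH}]\,,\qquad \overline\fp_\eta:=2\eta\int_0^\infty\dd t\,\e^{-2\eta t}\,\fp_t\,.
\]
By \eqref{conv}, the averaged position density at time $t$ is $|\psi|^2*\fp_t$ for every initial state $\psi\in\cH$.

\begin{thm}[\textbf{Quantum diffusion}]\label{thm:diff}
Let $n\to\infty$ and $t=t_n\to\infty$ with $t=o(n^{1/72})$. Then
\begin{equation}\label{clt}
\int\fp_t(\dd x)\,\exp\Big(\frac{\ii k\cdot x}{R\sqrt t}\Big)\longrightarrow\int\rho(\dd E)\,\e^{-\sD(E)|k|^2}
\end{equation}
for every $k\in\R^2$, and
\begin{equation}\label{msd}
\frac1{R^2t}\int\fp_t(\dd x)\,|x|^2\longrightarrow4\int\rho(\dd E)\,\sD(E)\,.
\end{equation}
\end{thm}

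Thus the displacement is asymptotically a mixture of Gaussians, with diffusion coefficients $(2n+1)\sD(E)$.

\begin{thm}[\textbf{Spreading at infinite time}]\label{thm:loc}
If $\ell_n=o(n^{1/2+1/144})$, then
\[
\limsup_{n\to\infty}\;\limsup_{\eta\downarrow0}\;\overline\fp_\eta\big(\{|x|\le\ell_n\}\big)\le\rho\big(\{\sD=0\}\big)\,.
\]
\end{thm}

The proofs are given in Subsection \ref{sec:proofs}.

\begin{remarks}
\begin{enumerate}
\item[(i)] For Gaussian noise we have $r=m$. Then $\rho$ is the semicircle law on $[-2,2]$ and $\sD(E)=(1-E^2/4)_+^{1/2}$. If $\eta\to0$ and $n^{1/72}\eta\to\infty$, Theorem \ref{thm:cond} gives
\[
\frac{\sigma_n(E,\eta)}{n+\frac12}\longrightarrow\frac1{\pi^2}\Big(1-\frac{E^2}4\Big)_+
\]
uniformly in $E$. This is the law \eqref{AUlaw}. The limit in \eqref{msd} equals $32/(3\pi)$, and the bound in Theorem \ref{thm:loc} is zero. A mixture of Gaussians of the same kind as in \eqref{clt} occurs for band matrices \cite{EK}.
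\item[(ii)] For impurities of a single strength $v\ne0$ we have $\sD(E)=(1-(E-v)^2/4)_+^{1/2}$. Then $\rho$ is a shifted Marchenko--Pastur law, with density $\sD(E)/(\pi(1+vE))$ and an atom of mass $(1-v^{-2})_+$ at $-1/v$. In the same limit as in (i), and for $|E-v|<2$,
\[
\frac{\sigma_n(E,\eta)}{n+\frac12}\longrightarrow\frac1{\pi^2}\,\frac{1-(E-v)^2/4}{1+vE}\,.
\]
If there is more than one impurity per flux quantum, that is $|v|<1$, the peak value is again $1/\pi^2$. It is attained at $E=-v$.
\end{enumerate}
\end{remarks}

\subsection{Estimates for fourth moments}

As a function of $|q|$, the form factor $f(q)$ is the characteristic function of the position in the $n$th state of the harmonic oscillator. So $f(q)^2$ is the characteristic function of the difference of two independent such positions. This difference has variance $R^2$ and fourth moment $9n^2+9n+3\le3R^4$. Writing $p:=R|q|$, we obtain
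\begin{equation}\label{taylor}
0\le\frac{p^2}2-\big(1-f(q)^2\big)\le\frac{p^4}8\,,\qquad 6-8f(q)^2+2f(2q)^2\le3p^4\,.
\end{equation}

\begin{lemma}\label{lem:fourth}
For $t\ge0$ and $0<\eta\le1$, the integrals of $x_1^4$ with respect to $\fp_t$, $\overline\fp_\eta$, and $\fp[G]$ are at most
\[
CR^4(t+t^2)^2\,,\qquad CR^4\eta^{-4}\,,\qquad CR^4\eta^{-6}\,,
\]
respectively.
\end{lemma}

\begin{proof}
For $A\in\cN$ put $\Delta_qA:=\alpha_q(A)-2A+\alpha_{-q}(A)$. The definition of $\fp[A]$ gives
\begin{equation}\label{second}
\|\Delta_qA\|_2^2=\int\fp[A](\dd x)\,(2-2\cos q\cdot x)^2\,.
\end{equation}
Let $W_q=U_a$ and $V_\pm:=\alpha_{\pm q}(H)-H$. These are operators of the type considered in Lemma \ref{lem:sa}, with $Q=\Pi_{\pm a}-\Pi_0$. By \eqref{frame},
\[
\tr(\Pi_{\pm a}-\Pi_0)^2=2-2f(q)^2\,,\qquad \tr(\Pi_a-2\Pi_0+\Pi_{-a})^2=6-8f(q)^2+2f(2q)^2\,.
\]
That lemma and \eqref{taylor} give $\|V_\pm\|_4\le Cp$ and $\|V_++V_-\|_2\le Cp^2$. Duhamel's formula to second order and H\"older's inequality now yield
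\[
\|\Delta_q\e^{-\ii tH}\|_2\le t\,\|V_++V_-\|_2+\frac{t^2}2\big(\|V_+\|_4^2+\|V_-\|_4^2\big)\le C(t+t^2)p^2\,.
\]
To justify the first inequality for unbounded operators, approximate $H$ and $V_\pm$ in the norm $\|\cdot\|_4$ by spectral truncations. The exponentials converge because $\|\e^{-\ii tA}-\e^{-\ii tA'}\|_2\le t\|A-A'\|_2$ for self-adjoint $A,A'$ of finite $2$-norm. This last bound follows by writing both squared norms as integrals against the positive measure $\tau(1_{\dd E}(A)1_{\dd E'}(A'))$.

Since $G=\ii\int_0^\infty\dd t\,\e^{\ii tz}\e^{-\ii tH}$, we also have $\|\Delta_qG\|_2\le C\eta^{-3}p^2$. We divide \eqref{second} by $|q|^4$, let $q\to0$ along the first axis, and apply Fatou's lemma. This proves the claims for $\fp_t$ and $\fp[G]$. The one for $\overline\fp_\eta$ follows by integration over $t$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:cond}, \ref{thm:diff}, and \ref{thm:loc}}\label{sec:proofs}

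We use two elementary bounds, valid for all $p>0$ and $q=(p/R,0)$. Every finite measure $\fp$ with a fourth moment satisfies
\begin{equation}\label{transfer}
\bigg|\frac1{R^2}\int\fp(\dd x)\,x_1^2-\frac2{p^2}\int\fp(\dd x)\,(1-\cos q\cdot x)\bigg|\le\frac{p^2}{R^4}\int\fp(\dd x)\,x_1^4\,.
\end{equation}
Furthermore, \eqref{taylor} and $0\le\im r\le1$ imply
\begin{equation}\label{pole}
1-\frac\eta{\eta+(1-f(q)^2)\im r}=\frac{p^2\im r}{2\eta}+\mathcal O(p^4\eta^{-2})\,.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:cond}]
We apply \eqref{transfer} to $\fp[G]$, for which the cosine integral equals $K_0-K_q$. Theorem \ref{thm:two}, Lemma \ref{lem:fourth}, \eqref{pole}, and $\im m\le\eta^{-1}$ give
\[
\frac{\eta^2}{R^2}\int\fp[G](\dd x)\,x_1^2=\im m\,\im r+\mathcal O\big(p^2\eta^{-4}+p^{-2}n^{-1/4}\eta^{-13}\big)\,.
\]
The choice $p^2=n^{-1/8}\eta^{-9/2}$ makes the error $\mathcal O(n^{-1/8}\eta^{-17/2})$. It remains to multiply by $R^2/(2\pi^2)=(n+\frac12)/\pi^2$.
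\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diff}]
We first treat the time averages. By Plancherel's theorem in the time variable, the Fourier transform of $\overline\fp_\eta$ is
\[
\Psi_\eta(q)=\frac\eta\pi\int_\R\dd E\,K_q(E+\ii\eta)\,.
\]
Put $\rho^\eta(\dd E):=\pi^{-1}\im m(E+\ii\eta)\,\dd E$. We claim that
\begin{equation}\label{abel}
\Psi_\eta(q)=\int\rho^\eta(\dd E)\,\frac\eta{\eta+(1-f(q)^2)\im r(E+\ii\eta)}+\mathcal O(n^{-1/8}\eta^{-7})\,.
\end{equation}
Let $L\ge2$. By Theorem \ref{thm:two} the range $|E|\le L$ contributes an error of at most $CLn^{-1/4}\eta^{-14}$. The range $|E|>L$ contributes at most $C/L$ to each side. On the left this holds because $\eta|K_q|\le\eta K_0=\im\tau(G)$ and $\rho_n$ has second moment $\|H\|_2^2=1$. On the right it holds because $\im m=|m|^2\im\omega\le2(|E|-1)^{-2}$. We take $L=n^{1/8}\eta^7$. If this number is less than $2$, then \eqref{abel} is trivial.

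Next we apply \eqref{transfer} to $\overline\fp_\eta$. By \eqref{abel}, \eqref{pole}, and Lemma \ref{lem:fourth},
\begin{equation}\label{abel2}
\frac\eta{R^2}\int\overline\fp_\eta(\dd x)\,x_1^2=\int\rho^\eta(\dd E)\,\im r(E+\ii\eta)+\mathcal O\big(n^{-1/16}\eta^{-9/2}\big)\,.
\end{equation}
Here we have minimized the error $\mathcal O(p^2\eta^{-3}+p^{-2}n^{-1/8}\eta^{-6})$ over $p$.

Now fix $b>0$ and $k\in\R^2$, and put $\eta=b/(2t)$ and $q=k/(R\sqrt t)$. The errors in \eqref{abel} and \eqref{abel2} tend to zero, since $t=o(n^{1/72})$. By \eqref{taylor} we have $(1-f(q)^2)/\eta\to|k|^2/b$. Moreover, $\rho^\eta\to\rho$ weakly and $\im r(\cdot+\ii\eta)\to\sD$ uniformly. With $\overline\sD:=\int\rho(\dd E)\,\sD(E)$ we obtain
\begin{equation}\label{limits}
\Psi_\eta(q)\to\int\rho(\dd E)\,\frac b{b+\sD(E)|k|^2}\,,\qquad
\frac1{R^2t}\int\overline\fp_\eta(\dd x)\,x_1^2\to\frac{2\overline\sD}b\,.
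\end{equation}

To remove the time average we use the following fact. Let $\nu_n$ and $\nu$ be even measures on $\R$ such that
\begin{equation}\label{tauber}
\int\frac{\nu_n(\dd u)}{b^2+u^2}\to\int\frac{\nu(\dd u)}{b^2+u^2}<\infty\qquad\text{for all }b>0\,.
\end{equation}
Then $\int\nu_n(\dd u)\,h(u)\to\int\nu(\dd u)\,h(u)$ for every continuous $h$ with $(1+u^2)h(u)$ bounded. Indeed, the functions $(1+u^2)/(b^2+u^2)$ span a dense subspace of the even continuous functions on $\R\cup\{\infty\}$. So the measures $(1+u^2)^{-1}\nu_n$ converge weakly on this compact space, and the limit has no mass at infinity.

The Fourier transform of $\fp_s$ is $\Phi_s(q)=\tau(\alpha_{-q}(\e^{\ii sH})\,\e^{-\ii sH})$. It is real, since $\fp_s$ is even. It is also positive definite in $s$, because $A\mapsto\alpha_{-q}(\e^{\ii sH})A\,\e^{-\ii sH}$ is a unitary group for the norm $\|\cdot\|_2$. Hence $\Phi_{ts}(q)=\int\nu_n(\dd u)\cos(su)$ with an even probability measure $\nu_n$, and
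\begin{equation}\label{mono}
\Psi_{b/(2t)}(q)=\int\nu_n(\dd u)\,\frac{b^2}{b^2+u^2}\,.
\end{equation}
By \eqref{limits}, condition \eqref{tauber} holds with $\nu$ the $\rho$-mixture of Cauchy laws of width $\sD(E)|k|^2$, where width zero means the point mass at $0$. All these are probability measures, so $\nu_n\to\nu$ weakly. Integrating $\cos u$ gives \eqref{clt}.

Finally, $S(s):=\int\fp_s(\dd x)\,x_1^2$ is the limit of the real negative definite functions $2(1-\Phi_s(q'))/|q'|^2$ as $q'\to0$ along the first axis. It is continuous at $s=0$ by Lemma \ref{lem:fourth}. The L\'evy--Khintchine formula provides even measures $\nu_n$ with
\[
\frac{S(ts)}{R^2t}=\int\nu_n(\dd u)\,\frac{2-2\cos(su)}{u^2}\,.
\]
We integrate this against $b\,\e^{-bs}\dd s$ over $s>0$ and use \eqref{limits}. The result is \eqref{tauber} with $\nu(\dd u)=\overline\sD\,\dd u/\pi$. The choice $h(u)=(2-2\cos u)/u^2$ gives $S(t)/(R^2t)\to2\overline\sD$. The same argument applies to $x_2$, and \eqref{msd} follows.
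\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
Choose $t=t_n\to\infty$ with $t=o(n^{1/72})$ and $\ell_n=o(R\sqrt t)$. For $c>0$ let $\mathcal G_c$ be the centred Gaussian law on $\R^2$ with covariance $c$ times the identity. Its characteristic function is $\e^{-c|x|^2/2}$, and therefore
\[
\overline\fp_\eta(\{|x|\le\ell_n\})\le\exp\Big(\frac{c\,\ell_n^2}{2R^2t}\Big)\int\mathcal G_c(\dd k)\,\Psi_\eta\Big(\frac k{R\sqrt t}\Big)\,.
\]
By \eqref{mono}, $\Psi_\eta(q)$ is non-decreasing in $\eta$. For all $\eta\le1/(2t)$ we may thus replace $\Psi_\eta$ by $\Psi_{1/(2t)}$. By \eqref{limits} and dominated convergence, the resulting bound tends to
\[
\int\mathcal G_c(\dd k)\int\frac{\rho(\dd E)}{1+\sD(E)|k|^2}
\]
as $n\to\infty$. This in turn tends to $\rho(\{\sD=0\})$ as $c\to\infty$.
\end{proof}

\section{On the range of validity}

The exponents above are far from optimal, since every resolvent has been bounded by its norm $1/\eta$. Some restriction on the time is nevertheless expected to be necessary. At fixed $n$ the states at almost all energies are believed to be localized, so that diffusion eventually stops. We prove nothing about that regime except Theorem \ref{thm:loc}. Like \cite{W,BGI,HLW}, we have also left out the coupling between different Landau levels.

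\appendix

\section{Self-adjointness and integration by parts}

\begin{lemma}\label{lem:sa}
Let $Q$ be a real linear combination of finitely many projections $\Pi_x$, and put $Q_w:=U_wQU_w^*$. Then $V:=\int\xi(\dd w)\,Q_w$ is almost surely essentially self-adjoint on $\cS$. Along a sequence $L\to\infty$ it is almost surely the strong resolvent limit of the Hilbert--Schmidt operators $V_L:=\int_{|w|\le L}\xi(\dd w)\,Q_w$. Its closure is affiliated with $\cN$, and
\[
\|V\|_2^2=\tr Q^2\,,\qquad \|V\|_4^4\le C(\tr Q^2)^2\,.
\]
\end{lemma}

\begin{proof}
With respect to the pair $X$, the Weyl symbol of $V$ is the convolution of $\xi$ with a real Schwartz function. Each of its derivatives is a stationary field with finite fourth moment. By the Sobolev inequality on unit squares and the convergence of $\sum_{j\in\mathbb Z^2}(1+|j|)^{-4}$, each derivative is almost surely bounded by a multiple of $1+|x|$.

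Let $N:=1+X_1^2+X_2^2$. The symbol of $[V,N]$ is a multiple of the Poisson bracket, so it grows at most quadratically, as do all its derivatives. By the weighted Calder\'on--Vaillancourt theorem, $VN^{-1}$ and $N^{-1/2}[V,N]N^{-1/2}$ are bounded. Nelson's commutator theorem \cite[Theorem X.37]{RS} shows that $V$ is essentially self-adjoint on $\cS$, and also on the span of the eigenvectors of $N$. Its spectral projections are covariant.

The orthogonality relations for Weyl operators give $\int\mu(\dd w)\,Q_w^2=\tr Q^2$. Hence, for $\psi\in\cS$,
\[
\E\|V\psi\|^2=\|\psi\|^2\tr Q^2\,,\qquad \E\|(V-V_L)\psi\|^2=\int_{|w|>L}\mu(\dd w)\,\|Q_w\psi\|^2\to0\,.
\]
A subsequence of $V_L$ therefore converges almost surely on a core of $V$, and thus in the strong resolvent sense.

By the product formula for stochastic integrals, $V_L^2\ph_0$ has chaos components of orders $2$, $1$, and $0$. Their kernels are $Q_wQ_{w'}\ph_0$, $vQ_w^2\ph_0$, and $\int\mu(\dd w)\,Q_w^2\ph_0$, with $|w|,|w'|\le L$ throughout. Their mean squares are at most $2(\tr Q^2)^2$, $C(\tr Q^2)^2$, and $(\tr Q^2)^2$, where we used $\|Q\|^2\le\tr Q^2$. The fourth moment of a spectral measure is lower semicontinuous under strong resolvent convergence. Fatou's lemma now gives the bound on $\|V\|_4$.
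\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ibp}]
Replace $H$ by its cut-off $H_L$ from Lemma \ref{lem:sa}. This is a first-order stochastic integral with values in the Hilbert--Schmidt operators, and $\la\psi|Z\psi'\ra$ is a smooth function of it with bounded derivative. By the chain rule for the Gaussian part and the difference rule for the Poisson part \cite{SUV}, its derivative is the stated difference quotient for $|w|\le L$, and zero otherwise. As $L\to\infty$, the variables and their derivatives converge pointwise. The variables are uniformly bounded, and \eqref{derbound} holds uniformly in $L$. Since $\p$ is closed, the first claim follows.

For a bounded variable $F$ in the domain of $\p$ and $h\in\mathrm L^2(\mu)$, duality and the product rule give
\[
\xi(h)F=\delta\big(h(w)F^y\big)+\int\lambda(\dd y)\,h(w)\,\p_yF\,.
\]
Let $(e_j)$ be an orthonormal basis of $\cH$. We apply this identity to $h(w)=\la\psi|\Pi_we_j\ra$ and $F=\la e_j|Z\psi'\ra$, for which $\xi(h)=\la H\psi|e_j\ra$, and sum over $j$. The partial sums on the left are dominated by $\eta^{-2}\|H\psi\|\|\psi'\|$. Those in the argument of $\delta$ are dominated by $\eta^{-2}|\la\psi|\ph_w\ra|\|\psi'\|$. Those in the last integrand are dominated by $|\la\psi|\ph_w\ra|\,\|(\p_yZ)\psi'\|$, whose integral is uniformly bounded by \eqref{derbound}. Dominated convergence and the closedness of $\delta$ give \eqref{ibp}.
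\end{proof}

\end{document}
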